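\documentclass[oneside]{amsart}
\usepackage{amssymb,mathtools,a4wide}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nb}{\mathbb N}
\newcommand{\Rb}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\Ind}{\mathbf 1}
\DeclareMathOperator{\spl}{split}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\diam}{diam}

\title{The noncommutative Stein ergodic theorem in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

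\begin{abstract}
We determine the sets of times along which the powers of every symmetric Markov operator on a semifinite von Neumann algebra satisfy a maximal inequality of weak type $(1,1)$. They are the sets whose dyadic tree has finite splitting number. The same condition characterizes the individual ergodic theorem in $L_1$.

The inequality holds for merely positive maps, with a constant depending only on the splitting number. It applies to symmetric random walks on any locally compact group, amenable or not. The proof uses the growth of a determinant in place of a Calder\'on--Zygmund decomposition.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a symmetric Markov operator on a probability space. Stein \cite{Ste} and Rota \cite{Rot} showed that no Ces\`aro averaging is needed in the ergodic theorem for $T$: the iterates $T^{2n}f$ converge almost everywhere if $f\in L_p$ and $p>1$. Ornstein \cite{Orn} showed that this is false for $p=1$. Tao \cite{Tao} later adapted his construction to spherical averages on free groups.

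For von Neumann algebras, Yeadon \cite{Yea} proved the weak type $(1,1)$ inequality for Ces\`aro averages, and Junge and Xu \cite{JX} proved Stein's theorem for $p>1$. Versions of Rota's argument appear in \cite{AD,Hu}. Endpoint results for other averages have usually come from geometry. Hong, Liao and Wang \cite{HLW} use a doubling condition. Cadilhac and Wang \cite{CW} treat every amenable group: they pass to a sparse F\o lner subsequence, build a filtration from quasi-tilings, and compare the averages with the resulting martingale. A general Markov operator offers neither tilings nor a transference principle. It need not even have a Markov dilation \cite{HM}.

We ask which sets of times give an $L_1$ theory for all symmetric operators, and we answer this completely. The \emph{splitting number} $\spl(S)$ of a set $S$ is the largest depth of a full binary tree that embeds in the tree of dyadic intervals meeting $S$ (Definition \ref{def:split}). For example,
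\[
\spl\{2^k:k\ge0\}=1,\qquad \spl\{0,1,\dots,2^D-1\}=D .
\]
The integers with at most $D$ nonzero binary digits also have splitting number $D$.

\begin{thm}\label{thm:intro}
For an infinite set $S\subset\Nb$, the following are equivalent.
\begin{enumerate}
\item $\spl(S)<\infty$.
\item For every symmetric sub-Markov operator $T$ on a semifinite von Neumann algebra $(\M,\tau)$, the family $(T^n)_{n\in S}$ is of weak type $(1,1)$.
\item For every such $T$ whose spectrum on $L_2(\M)$ is nonnegative, and every $x\in L_1(\M)$, the sequence $(T^nx)_{n\in S}$ converges bilaterally almost uniformly.
\end{enumerate}
More precisely, let $\spl(S)\le D$, $f\in L_1(\M)_+$ and $\lambda>0$. Then there is a projection $q\in\M$ with
\begin{equation}\label{eq:weak}
\sup_{n\in S}\|q\,T^n(f)\,q\|_\infty\le\lambda
\qquad\text{and}\qquad
\tau(1-q)\le 1020\,(D+1)^2\,\frac{\|f\|_1}{\lambda}.
\end{equation}
\end{thm}

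The main contribution is the noncommutative inequality \eqref{eq:weak}. The necessity of (1) is a commutative statement. We obtain it from a variant of the constructions of Ornstein and Tao.

The obstacle to \eqref{eq:weak} is truncation. For a function $u$, the bounded function $\min(u,1)$ already shows where $u$ is large. For an operator, a bound on $q\min(u,1)q$ gives no bound on $quq$, because the range of $q$ may have a small overlap with an eigenvector of huge eigenvalue. We therefore compare the operators $1+T^nf$ multiplicatively. Each comparison is paid for by an increment of
\[
\tau\log(1+T^nf),
\]
a quantity which, for unital $T$, increases with $n$ and never exceeds $\|f\|_1$.

We use several known ideas.
\begin{itemize}
\item The splitting number comes from Bateman's characterization of bounded directional maximal operators \cite{Bat}.
\item The comparison of sparse ergodic averages with a martingale is the strategy of \cite{JKRW,CW}. Here the martingale is replaced by a backward recursion, which is a determinant version of Cuculescu's construction \cite{Cuc}.
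\item The divergence in Lemma \ref{lem:B} is known in matrix analysis as the log-determinant, or Burg, divergence.
\item The final induction is a chaining argument of Rademacher--Menshov type.
\end{itemize}

Section \ref{sec:prelim} reduces Theorem \ref{thm:intro} to two statements and gives applications. Section \ref{sec:det} develops the determinant estimates, Section \ref{sec:max} proves the maximal inequality, and Section \ref{sec:nec} contains the counterexamples.

\section{Preliminaries and scheme of the proof}\label{sec:prelim}

\subsection{Noncommutative integration}
Throughout, $\tau$ is a normal semifinite faithful trace on $\M$, $\Nb$ contains $0$, and $\I=L_1(\M)\cap\M$.

A family of positive maps $(A_n)$ is of \emph{weak type $(1,1)$} with constant $C$ if, for all $f\in L_1(\M)_+$ and $\lambda>0$, some projection $q$ satisfies $\sup_n\|qA_n(f)q\|_\infty\le\lambda$ and $\tau(1-q)\le C\|f\|_1/\lambda$. Splitting an element into four positive ones extends this to all of $L_1(\M)$, with a larger constant. A sequence $(x_n)$ converges \emph{bilaterally almost uniformly} (b.a.u.) to $x$ if there are projections $q$, with $\tau(1-q)$ arbitrarily small, such that $\|q(x_n-x)q\|_\infty\to0$.

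\subsection{Markov operators and splitting numbers}
A \emph{symmetric sub-Markov operator} is a normal positive linear map $T:\M\to\M$ such that $T(1)\le1$, $\tau\circ T\le\tau$, and $\tau(T(x)y)=\tau(xT(y))$ for $x\in\I$ and $y\in\M$. It extends to a contraction of every $L_p(\M)$. We call it \emph{Markov} if $T(1)=1$, in which case it preserves $\tau$. Complete positivity is not assumed.

\begin{definition}\label{def:split}
Dyadic intervals are the sets $[j2^k,(j+1)2^k)$ with $j,k\in\mathbb Z$. For $S\subset\Rb_+$ and $D\ge0$, we say that $\spl(S)\ge D$ if there are dyadic intervals $I_v$ meeting $S$, indexed by the binary words of length at most $D$, such that $I_{v0}$ lies in the left half of $I_v$ and $I_{v1}$ lies in its right half. We put $\spl(\emptyset)=-1$.
\end{definition}

The splitting number is monotone under inclusion and invariant under multiplication by $2$. It does not increase when the points of $S$ are replaced by their integer parts.

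\subsection{Outline of the strategy and main results}
Rather than construct the projection $q$ directly, we find a common lower bound for a family of inverses. We write $\ee$ for Euler's number.

\begin{mainthm}\label{thm:A}
Let $T$ be a symmetric sub-Markov operator, and let $S\subset\Nb$ satisfy $\spl(S)\le D$, with $D\ge0$. For every $f\in L_1(\M)_+$ there is $c\in\M$ such that $0\le c\le1$,
\[
\tau(1-c)\le51(D+1)^2\|f\|_1,
\qquad\text{and}\qquad
c\le \ee\,(1+T^{2n}f)^{-1}\quad\text{for all }n\in S .
\]
\end{mainthm}

\begin{mainthm}\label{thm:B}
Let $S\subset\Nb$ satisfy $\spl(S)\ge2D$. There are a finite probability space $(X,m)$, a symmetric Markov operator $Q$ on it, and $f\ge0$ with $\|f\|_1\le1$, such that
\[
m\Big\{\sup_{n\in S}Q^nf>D/64\Big\}\ge\frac14 .
\]
\end{mainthm}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Assume (1). Take $c$ from Theorem \ref{thm:A} and let $q=\Ind_{[1/2,1]}(c)$. Then $\tau(1-q)\le2\tau(1-c)$. For $a=1+T^{2n}f$ with $n\in S$, we have $q\le2c\le2\ee\,a^{-1}$. Hence
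\[
\|qaq\|_\infty=\|a^{1/2}qa^{1/2}\|_\infty\le2\ee,
\]
and so $\|qT^{2n}(f)q\|_\infty\le5$.

The set $\{\lfloor n/2\rfloor:n\in S\}$ has splitting number at most $D$. Apply the preceding argument to this set, once with $5f/\lambda$ and once with $5Tf/\lambda$. The infimum of the two projections satisfies \eqref{eq:weak}. This proves (2).

Let $T$ be as in (3), and let $E$ be the projection of $L_2(\M)$ onto its fixed points. By Fatou's lemma, $E$ extends from $\I$ to a contraction of $L_1(\M)$. Junge and Xu \cite[Section 6]{JX} proved that $T^ny\to Ey$ b.a.u.\ for every $y\in L_2(\M)$.

Given $x\in L_1(\M)$ and $\delta>0$, choose $x_k\in\I$ with $\|x-x_k\|_1\le\delta4^{-k}$. By (2), Chebyshev's inequality and the result just quoted, there are projections $q_k$ with $\tau(1-q_k)\le C_D\delta2^{-k}$ such that
\[
\sup_{n\in S}\|q_k\,(T^n-E)(x-x_k)\,q_k\|_\infty\le2^{-k},
\qquad
\lim_n\|q_k\,(T^n-E)(x_k)\,q_k\|_\infty=0 .
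\]
Compressing by $\bigwedge_kq_k$ shows that $T^nx\to Ex$ b.a.u.\ along $S$. This proves (3).

Conversely, suppose that $\spl(S)=\infty$. Apply Theorem \ref{thm:B} to $2S$ with $D=64\cdot4^k$, obtaining $X_k$, $Q_k$ and $f_k$. On $\prod_{k\ge1}X_k$, let $T=\bigotimes_kQ_k^2$ and $f=\sum_k2^{-k}f_k\in L_1$. Then $T$ is symmetric Markov with nonnegative spectrum.

The events $\{\sup_{n\in S}Q_k^{2n}f_k>4^k\}$ are independent and have probability at least $1/4$. By the Borel--Cantelli lemma, $\sup_{n\in S}T^nf=\infty$ almost everywhere. Thus both (2) and (3) fail.
\end{proof}

\subsection{Further remarks}
The first application has no amenability, growth or moment hypothesis.

\begin{cor}
Let $\alpha$ be a weak* continuous trace-preserving action of a locally compact second countable group $G$ on $\M$. Let $\mu$ be a symmetric probability measure on $G$, and let $S\subset\Nb$ be infinite with $\spl(S)<\infty$. Then the averages
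\[
\int_G\alpha_g(x)\,d\mu^{*2n}(g),\qquad n\in S,
\]
are of weak type $(1,1)$, with a constant depending only on $\spl(S)$. They converge b.a.u.\ for every $x\in L_1(\M)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:intro} to $T=(\int\alpha_g\,d\mu(g))^2$.
\end{proof}

\begin{cor}\label{cor:semigroup}
Let $(T_t)_{t\ge0}$ be a semigroup of symmetric sub-Markov operators, strongly continuous on $L_1(\M)$. If $S\subset\Rb_+$ and $\spl(S)\le D$, then $(T_t)_{t\in S}$ is of weak type $(1,1)$ with constant $510(D+1)^2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:A} to $T=T_{2^{-k-1}}$ and the set $\{\lfloor2^kt\rfloor:t\in S\}$, obtaining $c_k$. Let $c$ be a weak* cluster point of $(c_k)$.

By the resolvent identity, $u\mapsto(1+u)^{-1}$ is continuous from $L_1(\M)_+$ to the weak* topology of $\M$. Thus $c\le\ee(1+T_tf)^{-1}$ for $t\in S$. The bound on $\tau(1-c)$ persists by lower semicontinuity of $\tau$. Pass to a spectral projection as above.
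\end{proof}

Corollary \ref{cor:semigroup} covers every symmetric Markov semigroup of Fourier multipliers on the von Neumann algebra of a discrete group. It also covers the heat semigroup on operator-valued functions on $\Rb^d$, uniformly in $d$. For the scalar heat semigroup more is known: see \cite{SS} for a bound $O(\log d)$ over all times, and \cite{Leb} for a dimension-free bound over $1\le t\le2$.

Two questions are not settled here. First, our bounds place the best universal constant between multiples of $D$ and $D^2$, and we do not determine its order. Second, we do not know whether the restriction on the times can be removed for Fourier multipliers, or for the operator-valued heat semigroup with a dimension-free constant.

\section{Determinants and truncations}\label{sec:det}

\subsection{The logarithmic determinant}
Let $\Pc$ be the set of positive invertible $a\in\M$ with $a-1\in\I$. It is stable under real powers, under $(a,b)\mapsto bab$, and under symmetric Markov operators. For $a\in\Pc$, put
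\[
\Phi(a)=\tau(\log a).
\]
This is the logarithm of the Fuglede--Kadison determinant. We use three standard facts.

First, for $a,b\in\Pc$,
\begin{equation}\label{eq:mult}
\Phi(b^{1/2}ab^{1/2})=\Phi(a)+\Phi(b).
\end{equation}
Indeed, for $x_s=b^{s/2}ab^{s/2}$ one has $\frac{d}{ds}\Phi(x_s)=\tau(x_s^{-1}x_s')=\Phi(b)$.

Second, let $\varphi$ be nondecreasing and locally Lipschitz on $(0,\infty)$, with $\varphi(1)=0$. For $y,y'\in\Pc$,
\begin{equation}\label{eq:mono}
y\le y'\quad\Longrightarrow\quad\tau(\varphi(y))\le\tau(\varphi(y')).
\end{equation}
This follows by integrating the inequalities
\begin{equation}\label{eq:distr}
\tau(\Ind_{(t,\infty)}(y))\le\tau(\Ind_{(t,\infty)}(y')),
\qquad
\tau(\Ind_{[0,t)}(y'))\le\tau(\Ind_{[0,t)}(y)),
\end{equation}
which hold whenever $0\le y\le y'$ in $\M$.

Third, Jensen's operator inequality for unital positive maps \cite{Cho} gives, for a symmetric Markov operator $Q$ and $a\in\Pc$,
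\begin{equation}\label{eq:jensen}
Q(a^{-1})\ge(Qa)^{-1},\qquad \Phi(Qa)\ge\Phi(a).
\end{equation}

\subsection{Relative truncations}
Let $c,w\in\Pc$ and $s\ge0$, and write $y=w^{-1/2}cw^{-1/2}$. The \emph{excess} of $c$ over $w$ with tolerance $s$ is
\[
\ex_s(c,w)=\tau\big((\log y-s)_+\big).
\]
To \emph{truncate $c$ at $\ee^sw$} means to replace it by
\[
c'=w^{1/2}\min(y,\ee^s)\,w^{1/2}\in\Pc .
\]
By \eqref{eq:mult},
\begin{equation}\label{eq:trunc}
c'\le c,\qquad c'\le\ee^sw,\qquad \Phi(c)-\Phi(c')=\ex_s(c,w).
\end{equation}
We call this decrease of $\Phi$ the \emph{cost} of the truncation. Since $\ee^v-\ee^s\ge\ee^s(v-s)$, we also have
\begin{equation}\label{eq:mass}
\tau\big((c-c')w^{-1}\big)=\tau\big((y-\ee^s)_+\big)\ge\ee^s\ex_s(c,w).
\end{equation}

\begin{lem}\label{lem:ex}
Let $c,d,w\in\Pc$ and $r,s\ge0$.
\begin{enumerate}
\item $\ex_s(c,w)=\ex_s(w^{-1},c^{-1})$.
\item If $c\le\ee^rd$, then $\ex_{r+s}(c,w)\le\ex_s(d,w)$.
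\item If $d\le c$, then $\ex_s(c,w)\le\Phi(c)-\Phi(d)+\ex_s(d,w)$ and $\ex_0(c,d)=\Phi(c)-\Phi(d)$.
\end{enumerate}
In particular, $\ex_s$ is nondecreasing in its first argument and nonincreasing in its second.
\end{lem}

\begin{proof}
The operators $w^{-1/2}cw^{-1/2}$ and $c^{1/2}w^{-1}c^{1/2}$ are unitarily equivalent in $\M$, which gives (1). For (2), apply \eqref{eq:distr} to $w^{-1/2}cw^{-1/2}\le\ee^rw^{-1/2}dw^{-1/2}$ and integrate. Finally,
\[
\Phi(c)-\ex_s(c,w)=\Phi(w)+\tau\big(\min(\log y,s)\big),
\]
and the right side is nondecreasing in $c$ by \eqref{eq:mono}. This gives the inequality in (3). The identity in (3) follows from \eqref{eq:mult}.
\end{proof}

\begin{lem}\label{lem:B}
For $c,w\in\Pc$, let
\[
B(c,w)=\tau(cw^{-1}-1)-\Phi(c)+\Phi(w).
\]
Then $B(c,w)\ge0$. For $0<\e\le1$, both $\ex_\e(c,w)$ and $\ex_\e(w,c)$ are at most $\frac2\e B(c,w)$.
\end{lem}

\begin{proof}
Let $v=\log(w^{-1/2}cw^{-1/2})$ and $\psi(t)=\ee^t-1-t\ge0$. Then $B(c,w)=\tau(\psi(v))$. The two excesses are $\tau((v-\e)_+)$ and $\tau((-v-\e)_+)$. Since $\psi$ is convex and $|\psi'(\pm\e)|\ge\e/2$, we have $\psi(t)\ge\frac\e2(|t|-\e)_+$.
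\end{proof}

The next lemma says that if two steps of a symmetric operator hardly increase the determinant of $x$, then they hardly change $x$.

\begin{lem}\label{lem:twostep}
Let $Q$ be a symmetric Markov operator, $x\in\Pc$ and $0<\e\le1$. Then
\[
\max\big\{\ex_\e(Q^2x,x),\ \ex_\e(x,Q^2x)\big\}\le\frac2\e\big(\Phi(Q^2x)-\Phi(x)\big).
\]
\end{lem}

\begin{proof}
Put $d=\big(Q((Qx)^{-1})\big)^{-1}$. By \eqref{eq:jensen}, $d\le Q^2x$. By symmetry and trace preservation,
\[
\tau(xd^{-1}-1)=\tau\big((Qx)(Qx)^{-1}-1\big)=0 .
\]
Hence $B(x,d)=\Phi(d)-\Phi(x)$, and Lemma \ref{lem:B} bounds $\ex_\e(x,d)$ and $\ex_\e(d,x)$ by $\frac2\e(\Phi(d)-\Phi(x))$. Lemma \ref{lem:ex} gives
\[
\ex_\e(x,Q^2x)\le\ex_\e(x,d),
\qquad
\ex_\e(Q^2x,x)\le\Phi(Q^2x)-\Phi(d)+\ex_\e(d,x).
\]
Both bounds follow, since $\Phi(d)\le\Phi(Q^2x)$.
\end{proof}

\section{The maximal inequality}\label{sec:max}

Until the final proof of this section, $T$ is symmetric Markov, $f\in\I_+$ and $0<\e\le1$. Set
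\[
P=T^2,\qquad a_n=1+P^nf,\qquad w_n=a_n^{-1},\qquad F(m,n)=\Phi(a_n)-\Phi(a_m)\quad(m\le n).
\]
The quantity $F$ is additive over adjacent intervals, and it is nonnegative by \eqref{eq:jensen}.

\subsection{Local estimates}

\begin{lem}\label{lem:local}
For integers $0\le h\le n$,
\begin{align}
\ex_\e(w_n,w_{n-h})&\le\tfrac2\e F(n-h,n),\label{eq:loc1}\\
\ex_\e(P^hw_n,w_n)&\le\tfrac2\e F(n-h,n).\label{eq:loc2}
\end{align}
\end{lem}

\begin{proof}
For \eqref{eq:loc1}, apply Lemma \ref{lem:twostep} with $Q=T^h$ and $x=a_{n-h}$, and use Lemma \ref{lem:ex}(1).

For \eqref{eq:loc2}, symmetry gives $\tau((P^hw_n)a_{n-h}-1)=\tau(w_na_n-1)=0$. As $B(P^hw_n,w_{n-h})\ge0$, it follows that $\Phi(P^hw_n)\le\Phi(w_{n-h})$. Thus
\[
\Phi(P^hw_n)-\Phi(w_n)\le F(n-h,n),
\]
and Lemma \ref{lem:twostep} applies with $x=w_n$.
\end{proof}

We need to truncate at several times simultaneously. For a finite set $N\subset\Nb$ and $c\in\Pc$, define
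\[
\Ex_s(c,N)=\inf\big\{\Phi(c)-\Phi(c'):\ c'\in\Pc,\ c'\le c,\ c'\le\ee^sw_n\text{ for all }n\in N\big\}.
\]
By \eqref{eq:trunc}, this is finite, and $\Ex_s(c,\{n\})\le\ex_s(c,w_n)$. It is nonincreasing in $s$ and nondecreasing in $N$.

\begin{lem}\label{lem:Ex}
The following hold for finite sets of times and $r,s\ge0$.
\begin{enumerate}
\item If $c\le\ee^rd$, then $\Ex_{r+s}(c,N)\le\Ex_s(d,N)$.
\item $\Ex_s(c,N\cup N')\le\Ex_s(c,N)+\Ex_s(c,N')$.
\item $\Ex_{r+s}\big(c,N\cup\bigcup_{n\in N}S_n\big)\le\Ex_r(c,N)+\sum_{n\in N}\Ex_s(w_n,S_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $d'$ be admissible in the definition of $\Ex_s(d,N)$. Truncating $c$ at $\ee^rd'$ gives an admissible element for $\Ex_{r+s}(c,N)$. By Lemma \ref{lem:ex}, the cost is
\[
\ex_r(c,d')\le\ex_0(d,d')=\Phi(d)-\Phi(d').
\]

For (2), take $c'$ admissible for $\Ex_s(c,N)$. Then $\Ex_s(c',N')\le\Ex_s(c,N')$ by (1), and the costs add.

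For (3), take $c'$ admissible for $\Ex_r(c,N)$. Then $\Ex_{r+s}(c',S_n)\le\Ex_s(w_n,S_n)$ for each $n\in N$ by (1). Now apply (2).
\end{proof}

\subsection{Lacunary times}
Times that approach a point geometrically from the left are easy to handle.

\begin{lem}[Decreasing gaps]\label{lem:dec}
Let $n_0<\dots<n_k$ satisfy $n_k-n_j\le n_j-n_{j-1}$ for $1\le j\le k$. Then
\[
\Ex_\e\big(w_{n_k},\{n_1,\dots,n_k\}\big)\le\tfrac2\e F(n_0,n_k).
\]
\end{lem}

\begin{proof}
By \eqref{eq:jensen}, $w_{n_k}\le P^{n_k-n_j}w_{n_j}$. So \eqref{eq:loc2} gives $\ex_\e(w_{n_k},w_{n_j})\le\frac2\e F(n_{j-1},n_j)$. Sum over $j$ using Lemma \ref{lem:Ex}(2).
\end{proof}

For times that move away to the right, direct comparisons with the initial time would use overlapping increments of $\Phi$. The next proposition avoids this and is the main step of the proof.

\begin{prop}[Increasing gaps]\label{prop:inc}
Let $n_0<\dots<n_k$ satisfy $n_{j-1}-n_0\le n_j-n_{j-1}$ for $1\le j\le k$. Then
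\[
\Ex_{4\e}\big(w_{n_0},\{n_0,\dots,n_k\}\big)\le\tfrac8\e F(n_0,n_k).
\]
\end{prop}

\begin{proof}
Write $g_j=n_j-n_{j-1}$, $F_j=F(n_{j-1},n_j)$ and $F=\sum_jF_j$.

\smallskip
\noindent\emph{The first recursion.}
Let $c_k=w_{n_k}$. For $j=k,\dots,1$, let $c_{j-1}$ be the truncation of $P^{g_j}c_j$ at $\ee^\e w_{n_{j-1}}$, and let $p_j$ be its cost. Put $p=\sum_jp_j$. Note that $c_j\le\ee^\e w_{n_j}$ for every $j$.

By symmetry and \eqref{eq:mass},
\[
\tau(c_{j-1}a_{n_{j-1}}-1)\le\tau(c_ja_{n_j}-1)-\ee^\e p_j .
\]
By \eqref{eq:jensen}, $\Phi(c_{j-1})\ge\Phi(c_j)-p_j$. Summing these inequalities gives
\[
\tau(c_0a_{n_0}-1)\le-\ee^\e p,\qquad \Phi(c_0)\ge\Phi(w_{n_k})-p .
\]
Therefore
\[
0\le B(c_0,w_{n_0})\le F-(\ee^\e-1)p .
\]
Together with Lemma \ref{lem:B} and $\tau(c_0a_{n_0}-1)\le0$, this yields
\begin{equation}\label{eq:first}
p\le\frac F\e,\qquad
\ex_\e(w_{n_0},c_0)\le\frac{2F}\e,\qquad
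\Phi(c_0)\le\Phi(w_{n_0})=\Phi(w_{n_k})+F .
\end{equation}

\smallskip
\noindent\emph{The second recursion.}
So far we only know that $c_0\le\ee^\e P^{n_j-n_0}w_{n_j}$. We remove the power of $P$ in two stages, each short enough for \eqref{eq:loc2} to involve only $F_j$.

Start with $d_k=c_k$. Given $d_j\le c_j$, truncate $P^{g_j}d_j$ at $c_{j-1}$. By Lemma \ref{lem:ex}, this costs at most
\[
\ex_0(P^{g_j}c_j,c_{j-1})=p_j .
\]
The result is bounded above by $\ee^\e P^{g_j}w_{n_j}$. Truncate it again, at $\ee^{2\e}w_{n_j}$, and call the outcome $d_{j-1}$. By Lemma \ref{lem:ex}(2) and \eqref{eq:loc2}, the second truncation costs at most $2F_j/\e$. Thus
\[
d_{j-1}\le c_{j-1},\qquad d_{j-1}\le P^{g_j}d_j,\qquad d_{j-1}\le\ee^{2\e}w_{n_j},
\]
and $\Phi(d_{j-1})\ge\Phi(d_j)-p_j-2F_j/\e$.

Let $h_j=n_{j-1}-n_0\le g_j$. For $1\le j\le k$ we now have
\[
d_0\le P^{h_j}d_{j-1}\le\ee^{2\e}P^{h_j}w_{n_j}.
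\]
Truncate $d_0$ successively at $\ee^{3\e}w_{n_1},\dots,\ee^{3\e}w_{n_k}$, and call the outcome $d$. Truncations preserve upper bounds, so the $j$-th one costs at most $2F_j/\e$, again by \eqref{eq:loc2}. Consequently
\[
d\le c_0,\qquad d\le\ee^{3\e}w_{n_j}\quad(0\le j\le k),\qquad \Phi(d)\ge\Phi(w_{n_k})-p-\frac{4F}\e .
\]

\smallskip
\noindent\emph{Conclusion.}
By \eqref{eq:first},
\[
\Ex_{3\e}\big(c_0,\{n_0,\dots,n_k\}\big)\le\Phi(c_0)-\Phi(d)\le\frac{6F}\e .
\]
Truncating $w_{n_0}$ at $\ee^\e c_0$ costs at most $2F/\e$, also by \eqref{eq:first}. Applying Lemma \ref{lem:Ex}(1) to the result completes the proof.
\end{proof}

\subsection{Induction on the splitting number}

\begin{prop}\label{prop:tree}
Let $I=[m,n)\subset\Rb_+$ be a dyadic interval of length at least $1$, and let $S\subset I\cap\Nb$ satisfy $\spl(S)\le D$. Then
\[
\Ex_{5(D+1)\e}(w_n,S)\le\frac{10(D+1)}\e F(m,n).
\]
\end{prop}

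\begin{proof}
The case $D=-1$ is trivial, so let $D\ge0$. Starting from $I$, repeatedly keep a half in which $S$ has the larger splitting number, and discard the other half. Stop at an interval $[t,t+1)$.

Every discarded interval $J$ satisfies $\spl(S\cap J)\le D-1$. Otherwise $S$ would have splitting number at least $D$ in both halves of some dyadic interval, and then $\spl(S)\ge D+1$.

The discarded intervals and $[t,t+1)$ partition $I$. Let $N$ consist of $t$ and the right endpoints of the intervals in this partition.

The lengths of the discarded intervals are distinct powers of $2$, and they decrease towards $t$ on each side. Hence the endpoints in $[m,t]$ satisfy the hypothesis of Lemma \ref{lem:dec}. Those in $[t,n]$ satisfy the hypothesis of Proposition \ref{prop:inc}, because $1+(1+2+\dots+2^{i-1})=2^i$. It follows that
\[
\Ex_{4\e}(w_t,N)\le\tfrac2\e F(m,t)+\tfrac8\e F(t,n).
\]
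By \eqref{eq:loc1}, $\Ex_\e(w_n,\{t\})\le\frac2\e F(t,n)$. Lemma \ref{lem:Ex}(3) therefore gives
\begin{equation}\label{eq:spine}
\Ex_{5\e}(w_n,N)\le\tfrac{10}\e F(m,n).
\end{equation}

For each discarded interval $J=[m_J,n_J)$, the induction hypothesis gives
\[
\Ex_{5D\e}(w_{n_J},S\cap J)\le\tfrac{10D}\e F(m_J,n_J).
\]
These intervals are disjoint, so the right sides sum to at most $\frac{10D}\e F(m,n)$. Each $n_J$ belongs to $N$, and $S\subset N\cup\bigcup_J(S\cap J)$. Combine these bounds with \eqref{eq:spine} using Lemma \ref{lem:Ex}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $T$ is Markov. Indeed, with $b=(1-T(1))^{1/2}$, the map $x\mapsto Tx+bxb$ is symmetric Markov, and its powers dominate those of $T$ on positive elements.

Suppose first that $f\in\I_+$ and that $S\subset[0,n)$, where $n$ is a power of $2$. We may assume $f\ne0$. Since $\log(1+u)\le u$,
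\[
F(0,n)\le\Phi(a_n)\le\|f\|_1 .
\]
Proposition \ref{prop:tree} with $\e=1/(5(D+1))$ gives
\[
\Ex_1(w_n,S)\le50(D+1)^2\|f\|_1 .
\]
The inequality $\Phi(a_n)\le\|f\|_1$ is strict, as $P^nf\neq 0$. So we can choose $c\in\Pc$ with $c\le w_n\le1$, with $c\le\ee\,w_k$ for all $k\in S$, and with $-\Phi(c)\le51(D+1)^2\|f\|_1$. As $1-c\le-\log c$, this $c$ has the required properties.

In general, apply this case to $S\cap[0,2^k)$ and $\min(f,k)$, and take a weak* cluster point of the resulting contractions. The inequalities pass to the limit by the resolvent identity and the lower semicontinuity of $\tau$.
\end{proof}

\section{Necessity of the splitting condition}\label{sec:nec}

As in \cite{Orn,Tao}, the idea is to keep mass on sets of very small measure and release it at prescribed times. Mass released earlier then forms a background for mass released later.

\begin{proof}[Proof of Theorem \ref{thm:B}]
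\emph{Separated times.}
We first find $A\subset S$ and nested blocks $A_v\subset A$, indexed by the binary words of length at most $D$. We require that $A_\emptyset=A$, that the blocks with $|v|=D$ are singletons, and that for $|v|<D$,
\begin{equation}\label{eq:sep}
A_v=A_{v0}\cup A_{v1},\qquad
\min A_{v1}-\max A_{v0}\ge\ell_v/2>0,\qquad\text{where }\ell_v=\diam A_v .
\end{equation}

Take intervals $(I_v)$ witnessing $\spl(S)\ge2D$. By induction, choose such systems of depth $D-1$ in $S\cap I_{00}$ and in $S\cap I_{11}$. The right half of $I_0$ and the left half of $I_1$ lie between them. The gap is therefore at least $|I_{00}|+|I_{11}|$, which is at least the sum of the two diameters. This proves \eqref{eq:sep}. In particular, diameters at least double from a block to its parent.

\smallskip
\noindent\emph{A chain on $A$.}
From $\sigma\in A$, make one of the following mutually exclusive moves. For each $v$ with $|v|<D$ and $\sigma\in A_v$, jump to a uniform point of $A_v$ with probability $1/(4\ell_v)$; call this a $v$-jump. With the remaining probability, stay at $\sigma$. The jump probabilities sum to at most $1/2$, and the resulting kernel $K$ is symmetric.

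Let $\sigma'\in A_{v0}$, $\sigma\in A_{v1}$ and $r=\sigma-\sigma'$, so that $\ell_v/2\le r\le\ell_v$. Put $\theta=1/(4\ell_v)$. The jumps attached to proper ancestors of $v$ have total probability at most $\theta$. The event that $r$ steps from $\sigma'$ contain no such jump, and exactly one $v$-jump, thus has probability at least
\[
r\theta(1-2\theta)^{r-1}\ge\tfrac18\cdot\tfrac12 .
\]
Given this event, the final position is uniform on $A_v$, since the remaining moves preserve that distribution. Hence $K^r(\sigma',\sigma)\ge1/(16|A_v|)$.

Summing over $\sigma'\in A_{v0}$ contributes $1/32$. The sets $A_{v0}$ with $\sigma\in A_{v1}$ are disjoint. So, if $j(\sigma)$ is the number of ones in the word labelling $\sigma$,
\begin{equation}\label{eq:pile}
\sum_{\sigma'\in A,\ \sigma'\le\sigma}K^{\sigma-\sigma'}(\sigma',\sigma)\ge1+\frac{j(\sigma)}{32}.
\end{equation}

\smallskip
\noindent\emph{Delays.}
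For $0<\eta\le1/2$, let
\[
X=\{(\sigma,i):\sigma\in A,\ 0\le i\le\sigma\},\qquad m_0(\sigma,i)=\eta^i .
\]
Define a kernel $Q$ on $X$ by the moves
\begin{align*}
(\sigma,i)&\to(\sigma,i-1)&&\text{with probability }1-\eta\quad(i\ge1),\\
(\sigma,i)&\to(\sigma,i+1)&&\text{with probability }\eta(1-\eta)\quad(i<\sigma),\\
(\sigma,0)&\to(\sigma',0)&&\text{with probability }(1-\eta)K(\sigma,\sigma'),
\end{align*}
staying put otherwise. This kernel is reversible for $m_0$, and $2^D\le m_0(X)\le2^{D+1}$.

Let $f=\sum_{\sigma'\in A}\eta^{-\sigma'}\Ind_{\{(\sigma',\sigma')\}}$, so that $\int f\,dm_0=2^D$. By reversibility,
\[
Q^\sigma f(\sigma,0)=\sum_{\sigma'\in A}Q^\sigma\big((\sigma',\sigma'),(\sigma,0)\big).
\]
In the limit $\eta\to0$, the chain started at $(\sigma',\sigma')$ reaches $(\sigma',0)$ at time $\sigma'$ and then follows $K$. So this sum tends to the left side of \eqref{eq:pile}.

At least half of the points of $A$ have $j(\sigma)\ge D/2$. For small $\eta$, all of them satisfy $Q^\sigma f(\sigma,0)>D/64$. Normalizing $m_0$ to a probability measure gives the theorem.
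\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} C. Anantharaman-Delaroche, \emph{On ergodic theorems for free group actions on noncommutative spaces}, Probab. Theory Related Fields 135 (2006), 520--546.
\bibitem{Bat} M. Bateman, \emph{Kakeya sets and directional maximal operators in the plane}, Duke Math. J. 147 (2009), 55--77.
\bibitem{CW} L. Cadilhac and S. Wang, \emph{Noncommutative maximal ergodic inequalities for amenable groups}, arXiv preprint, 2022.
\bibitem{Cho} M.-D. Choi, \emph{A Schwarz inequality for positive linear maps on $C^*$-algebras}, Illinois J. Math. 18 (1974), 565--574.
\bibitem{Cuc} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971), 17--27.
\bibitem{HM} U. Haagerup and M. Musat, \emph{Factorization and dilation problems for completely positive maps on von Neumann algebras}, Comm. Math. Phys. 303 (2011), 555--594.
\bibitem{HLW} G. Hong, B. Liao and S. Wang, \emph{Noncommutative maximal ergodic inequalities associated with doubling conditions}, Duke Math. J. 170 (2021), 205--246.
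\bibitem{Hu} Y. Hu, \emph{Maximal ergodic theorems for some group actions}, J. Funct. Anal. 254 (2008), 1282--1306.
\bibitem{JKRW} R. L. Jones, R. Kaufman, J. M. Rosenblatt and M. Wierdl, \emph{Oscillation in ergodic theory}, Ergodic Theory Dynam. Systems 18 (1998), 889--935.
\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. 20 (2007), 385--439.
\bibitem{Orn} D. Ornstein, \emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. 18 (1968/69), 473--477.
\bibitem{Rot} G.-C. Rota, \emph{An ``Alternierende Verfahren'' for general positive operators}, Bull. Amer. Math. Soc. 68 (1962), 95--102.
\bibitem{SS} D. Spector and C. B. Stockdale, \emph{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$}, arXiv:2609.05377.
\bibitem{Ste} E. M. Stein, \emph{On the maximal ergodic theorem}, Proc. Nat. Acad. Sci. U.S.A. 47 (1961), 1894--1897.
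\bibitem{Tao} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma 3 (2015), e27.
\bibitem{Yea} F. J. Yeadon, \emph{Ergodic theorems for semifinite von Neumann algebras I}, J. London Math. Soc. 16 (1977), 326--332.
\bibitem{Leb} \emph{The Lebesgue differentiation theorem in infinite dimensions}, preprint, arXiv:2612.15441.
\end{thebibliography}

\end{document}
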